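\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{esint}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Rp{\R^{n\times n}_+}
\newcommand\Wqc{W^{\mathrm{qc}}}
\newcommand\Wp{W^{\mathrm{qc}}_p}
\newcommand\Id{\mathrm{Id}}
\newcommand\id{\mathrm{id}}
\newcommand\dist{\mathop{\mathrm{dist}}}
\newcommand\cof{\mathop{\mathrm{cof}}}
\newcommand\eps{\varepsilon}
\newcommand\weakto{\rightharpoonup}
\newcommand\calC{\mathcal{C}}
\newcommand\calL{\mathcal{L}}

\begin{document}
\begin{center}
{\LARGE Relaxation with a constraint on the determinant\\[1mm]
in the absence of polyconvexity\\[5mm]}
Claude. Autonomous unpublished manuscript\\[5mm]
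\begin{minipage}[c]{0.8\textwidth}\small
We study elastic energies $\int W(Du)\,dx$ whose density grows like
$|F|^p+\theta(\det F)$, where $p\ge n$ and $\theta(t)\to\infty$ as $t\to0$.
Conti and Dolzmann identified the relaxation when the quasiconvex envelope of
$W$ is polyconvex. We remove this assumption and prove that the relaxation is
the integral of the $W^{1,p}$-quasiconvex envelope of $W$. For $n=2$ no
further hypothesis is needed. For $n\ge3$ we require $\theta(t)\le ct^{-q}$
near zero with $q<p/((n-1)p-n)$, which allows logarithmic singularities. For
these energies $W^{1,p}$-quasiconvexity is therefore equivalent to weak lower
semicontinuity, and it implies existence of minimizers. The main step is a
modification of boundary values which keeps the determinant positive and the
energy under control.
\end{minipage}
\end{center}

\section{Introduction}

If $W$ is a continuous integrand with growth of order $p$, then the functional
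\begin{equation}\label{eqI}
I[u]=\int_\Omega W(Du)\,dx
\end{equation}
is weakly lower semicontinuous on $W^{1,p}$ exactly when $W$ is quasiconvex,
and its relaxation is obtained by replacing $W$ with its quasiconvex envelope
\cite{Morrey,AF,Dac}. Stored energies of nonlinear elasticity lie outside this
theory, since they are infinite for $\det F\le0$ and blow up as $\det F\to0^+$.
For them, existence of minimizers is known under polyconvexity \cite{Ball77}.
Whether quasiconvexity suffices is Problem~1 in Ball's list \cite{Ball02}, see
also the survey \cite{BKsurvey}. Ball and Murat \cite{BM} showed that lower
semicontinuity forces the quasiconvexity inequality for all test functions in
$W^{1,p}$. This condition, called $W^{1,p}$-quasiconvexity, is thus the weakest
one that can be sufficient.

Conti and Dolzmann \cite{CD} considered densities comparable to
$|F|^p+\theta(\det F)$. They proved that $\int\Wqc(Du)\,dx$ bounds the
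relaxation of $I$ from above, and that it equals the relaxation if $p\ge n$ and
$\Wqc$ is polyconvex. Their theorem was extended to integrands depending on $x$
and $u$ \cite{CF}, and to classes of maps with $p>n-1$ \cite{MO}. In these works
too the lower bound comes from polyconvexity. For $p<n$ the constraint is
generally lost in the limit and the theory is different \cite{KRW}.

The obstacle to a lower bound is well known. Given a sequence converging weakly
to an affine map, one has to give it affine boundary values at small cost, and
the usual convex interpolation destroys the sign of the determinant. In the
plane, substitutes were found for uniformly bilipschitz sequences \cite{BKr} and
for uniformly quasiconformal ones \cite{BKa}. Such uniform bounds do not follow
from finiteness of the energy. Also in the plane, Astala, Faraco, Guerra, Koski
and Kristensen \cite{AFGKK1,AFGKK2} obtained lower semicontinuity from a
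stronger condition, principal quasiconvexity. Sobolev homeomorphisms can be
approximated by diffeomorphisms in two dimensions \cite{IKO} and, according to
the recent preprints \cite{OpenAI}, in three. However, convergence in $W^{1,p}$
does not by itself control $\int\theta(\det Du)\,dx$.

Here we carry out the modification of boundary values using only a bound on the
energy. As a consequence the polyconvexity assumption of \cite{CD} can be
dropped, provided that the envelope is defined with test functions in $W^{1,p}$
(Theorem~\ref{theorelax}). This answers Ball's question affirmatively for
$W^{1,p}$-quasiconvex densities in our class (Corollary~\ref{corlsc}). In two
dimensions we cover all growth conditions of \cite[Theorem~2.2]{CD}, including
$p=2$. In higher dimensions we cover all $p\ge n$, but we need a bound on the
rate at which $\theta$ blows up. Faster rates remain open, see
Remark~\ref{remscope}.

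Notation: $\Rp$ is the set of matrices with positive determinant, $|F|$ is the
operator norm, and $\id$ is the identity map. We write $B(x,r)$ for open balls,
$B_r=B(0,r)$, $Q_r=(-r,r)^n$ and $Q=Q_1$. The $W^{1,p}$-quasiconvex envelope of
$W$ is
\begin{equation}\label{eqdefWp}
\Wp(F)=\inf\Big\{\fint_Q W(D\varphi)\,dx:\ \varphi\in W^{1,p}(Q;\R^n),\
\varphi(x)=Fx\text{ on }\partial Q\Big\},
\end{equation}
and $W$ is $W^{1,p}$-quasiconvex if $W=\Wp$. The envelope $\Wqc$ of \cite{CD} is
given by the same formula with Lipschitz test functions. Polyconvex means
convex and lower semicontinuous as a function of the minors.

We use the following classical facts \cite{VG,Sverak,FG}. If
$u\in W^{1,n}_{\rm loc}(U;\R^n)$ and $\det Du>0$ a.e., then $u$ is continuous and
preimages of null sets are null. Further,
\begin{equation}\label{eqmax}
u(V)\subset\mathrm{conv}\,u(\partial V)\quad\text{for every open }V\Subset U,
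\end{equation}
and if $B(x,R)\Subset U$ and $0<|x-y|\le R/2$, then
\begin{equation}\label{eqmodulus}
|u(x)-u(y)|^n\le\frac{C}{\log(R/|x-y|)}\int_{B(x,R)}|Du|^n\,dz\,.
\end{equation}

\section{Main results}

\subsection{Relaxation of orientation-preserving models}

Throughout the paper $p\ge n\ge2$, and $\theta:(0,\infty)\to[0,\infty)$ is a
convex function with
\begin{equation}\label{eqtheta}
\theta(st)\le c(1+\theta(s))(1+\theta(t))\ \text{ for all }s,t>0,\qquad
\lim_{t\to0}\theta(t)=\infty\,.
\end{equation}
We set $\Phi(F)=1+|F|^p+\theta(\det F)$ on $\Rp$. The density
$W\in C^0(\Rp,[0,\infty))$ satisfies
\begin{equation}\label{eqgrowth}
\frac1c\Phi(F)-c\le W(F)\le c\,\Phi(F)\,,
\end{equation}
and both $\Phi$ and $W$ equal $\infty$ outside $\Rp$. These are the hypotheses
of \cite[Theorem~2.2]{CD}, without the polyconvexity of $\Wqc$. If $n\ge3$ we
assume in addition that
\begin{equation}\label{eqrate}
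\theta(t)\le c\,t^{-q}\ \text{ on }(0,1]\quad\text{for some }
0<q<\frac{p}{(n-1)p-n}\,.
\end{equation}

We record some elementary consequences. From (\ref{eqtheta}), applied
repeatedly with $s=2$ and $s=1/2$ for the second inequality, we get
\begin{equation}\label{eqsub}
\Phi(FG)\le C\Phi(F)\Phi(G)\,,\qquad\theta(t)\le C(t^{-q}+t^a)
\end{equation}
for some $q,a>0$. For $n\ge3$ we take $q$ as in (\ref{eqrate}). Since $p\ge n$,
the mean values of the minors of $D\varphi$ in (\ref{eqdefWp}) are the minors of
$F$. Jensen's inequality then gives
\begin{equation}\label{eqjensen}
\frac1c\Phi-c\le\Wp\le W\,.
\end{equation}
For $F\in\Rp$, the number $\Wp(F)$ is the infimum of $\fint_QW(FD\varphi)\,dx$
over all $\varphi\in\id+W^{1,p}_0(Q;\R^n)$ with $\Phi(D\varphi)\in L^1$. By
(\ref{eqsub}) each of these integrals is continuous in $F$. Hence $\Wp$ is upper
semicontinuous on $\Rp$, and in particular it is a Borel function.

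\begin{theorem}\label{theobounds}
Assume (\ref{eqtheta}), (\ref{eqgrowth}) and, if $n\ge3$, (\ref{eqrate}). Let
$\Omega\subset\R^n$ be open, bounded and Lipschitz, and let
$u\in W^{1,p}(\Omega;\R^n)$. Every sequence $u_j\weakto u$ in $W^{1,p}$ satisfies
\[
\int_\Omega\Wp(Du)\,dx\le\liminf_{j\to\infty}\int_\Omega W(Du_j)\,dx\,.
\]
Moreover, there is a sequence $u_j\weakto u$ with $u_j-u\in W^{1,p}_0$ along
which $\int_\Omega W(Du_j)\,dx$ converges to the left-hand side.
\end{theorem}
\begin{proof}
Combine Lemma~\ref{lemlower} and Lemma~\ref{lemrecovery} below.
\end{proof}

\begin{theorem}\label{theorelax}
In the setting of Theorem~\ref{theobounds} let $\Omega$ be connected, let
$\Gamma_D\subset\partial\Omega$ be relatively open, possibly empty, and let
$u_0\in W^{1,p}(\Omega;\R^n)$. Let $f\in C^0(\R^n)$ satisfy
$|f(y)|\le c(1+|y|^r)$ with $0\le r<p$. On
\[
X=\{u\in W^{1,p}(\Omega;\R^n):\det Du>0\text{ a.e.},\ u=u_0\text{ on }\Gamma_D\}
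\]
define
\[
E[u]=\int_\Omega(W(Du)+f(u))\,dx\,,\qquad
E^*[u]=\int_\Omega(\Wp(Du)+f(u))\,dx\,,
\]
and set $E=E^*=\infty$ on $L^1\setminus X$. Then:
\begin{enumerate}
\item For every $u\in L^1(\Omega;\R^n)$,
\[
E^*[u]=\inf\{\liminf_{j\to\infty}E[u_j]:u_j\to u\text{ in }L^1\}\,.
\]
\item If $\Gamma_D\neq\emptyset$ and $E\not\equiv\infty$, then $E^*$ has a
minimizer in $X$, and $\min E^*=\inf E$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Rellich's theorem, $\int_\Omega f(u)\,dx$ is weakly continuous on $W^{1,p}$.
The sequence from Theorem~\ref{theobounds} therefore shows that the infimum in
the first assertion is at most $E^*[u]$.

Conversely, let $u_j\to u$ in $L^1$ with $E[u_j]$ bounded above. By
(\ref{eqgrowth}) and Poincar\'e's inequality,
$\|Du_j\|_p^p\le C(1+\|Du_j\|_p^r)$. Hence $u_j\weakto u$ in $W^{1,p}$, and
$u=u_0$ on $\Gamma_D$. By Theorem~\ref{theobounds}, $\Wp(Du)$ is integrable, so
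$u\in X$ by (\ref{eqjensen}). The same theorem gives
$E^*[u]\le\liminf E[u_j]$.

If $\Gamma_D\ne\emptyset$, a minimizing sequence for $E$ is bounded in $W^{1,p}$
by the same estimate. A subsequence converges in $L^1$ to some $u$, and the first
assertion gives $E^*[u]\le\inf E\le\inf E^*$.
\end{proof}

\begin{corollary}\label{corlsc}
Under the assumptions of Theorem~\ref{theobounds}, the functional (\ref{eqI}) is
sequentially weakly lower semicontinuous on $W^{1,p}(\Omega;\R^n)$ if and only if
$W$ is $W^{1,p}$-quasiconvex. In that case the functional $E$ in
Theorem~\ref{theorelax}(2) attains its minimum.
\end{corollary}
\begin{proof}
If $W=\Wp$, apply the two theorems. If $I$ is lower semicontinuous, the second
part of Theorem~\ref{theobounds} with $u(x)=Fx$ gives $W(F)\le\Wp(F)$.
\end{proof}

\begin{remark}\label{remscope}
\begin{enumerate}
\item One always has $\Wp\le\Wqc$. If $\Wqc$ is polyconvex, Jensen's inequality
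gives equality. In our range of parameters we thus recover
\cite[Theorem~2.2]{CD}. We do not know whether $\Wp=\Wqc$ in general.
\item For $n\ge3$ all results remain true if a term $|\cof F|^s$ with any
$s\ge1$ is added to $\Phi$. The additional estimate is given in
Remark~\ref{remcof}.
\item We do not know whether (\ref{eqrate}) can be removed for $n\ge3$. It enters
only through Lemma~\ref{lemfill}. The incompressible case is not treated here.
\end{enumerate}
\end{remark}

\subsection{Examples}

Consider the multiwell densities
\[
W(F)=\dist{}^p\Big(F,\bigcup_{i=1}^NSO(n)U_i\Big)+\theta(\det F)\,,\qquad
U_i\in\Rp\,.
\]
In \cite{CD} the relaxation was found for $n=p=2$ and two wells with equal
determinants, by means of an explicit formula for $\Wqc$. For $n=2$,
Theorem~\ref{theorelax} applies to any number of wells, any $p\ge2$ and any
$\theta$ obeying (\ref{eqtheta}), for instance $\theta(t)=t^2+t^{-q}$ with $q>0$
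arbitrary.

For $n=3$, condition (\ref{eqrate}) reads $q<p/(2p-3)$. It holds for all $p\ge3$
if $\theta(t)=t-1-\log t$ or $\theta(t)=t^2+t^{-1/2}$, and for $p=3$ it allows
every $q<1$. This includes three wells describing a cubic-to-tetragonal
transformation. No knowledge of the envelope is required.

\subsection{Strategy of the proof}

By blow-up, the lower bound reduces to the following task. A map $u$ with
bounded energy is uniformly close to the identity, and we must join it to the
identity across a thin layer in which the mean energy stays bounded. We do this
in two steps.

The first step reduces the task to filling holes. We cut the layer into Whitney
cubes, remove a ball from each, and immerse the remainder into the domain of $u$.
The immersion $\alpha$ magnifies all cubes to about the same size. The local
conjugate $\alpha^{-1}\circ u\circ\alpha$ has energy density comparable to that
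of $u$, and it tends to the identity where the cubes accumulate. This idea comes
from Kirby's torus trick \cite{Kirby} in the hyperbolic form due to Sullivan
\cite{Sullivan}. We use the Whitney tiling in place of a closed hyperbolic
manifold.

In \cite{Kirby,Sullivan} the holes are filled with the Schoenflies theorem. Its
proof involves $u^{-1}$, which in our setting may not exist and has no energy
bound. The second step is therefore a different filling. We shrink a ball in the
target to a point, and we compress its preimage to a null set. The use of nested
shrinking maps is reminiscent of Brown's proof of the Schoenflies theorem
\cite{Brown}, but here the two rates have to be matched. The preimages are
irregular, and this causes a loss at each stage. We let the stages contract at a
doubly exponential rate, so that all these losses are negligible.

In general we can compress the preimage in one direction only. If points at
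distance $d$ from a hypersurface are sent to a sphere of radius $d^\gamma$, the
gradient is of order $d^{\gamma-1}$ and the determinant of order
$d^{n\gamma-1}$. The energy is then finite for $1-1/p<\gamma<(1+q)/(nq)$, which
explains (\ref{eqrate}). In the plane the Riemann mapping theorem lets us
compress in both directions, and the restriction disappears.

The upper bound uses the idea of \cite{CD} of composing $u$ with a generically
translated test function. We extend it to test functions in $W^{1,p}$.

\section{Construction of orientation-preserving extensions}

\subsection{Compression of compact sets}

\begin{lemma}\label{lemcompress}
Let $0<h<1$, and let $K'\subset K\subset B_5$ be compact sets with
$\dist(K',\R^n\setminus K)\ge3\sqrt n\,h$. Consider the two cases
\begin{itemize}
\item[(a)] $m=1$ and $L=Ch^{-n}$;
\item[(b)] $m=n=2$, the set $\R^2\setminus K$ is connected, and
$L=\exp(Ch^{-2})$.
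\end{itemize}
Here $C$ is a suitable constant depending only on $n$. In either case, for every
$\delta\in(0,1]$ there is a bilipschitz homeomorphism $\psi$ of $\R^n$, equal to
the identity outside $K$, such that almost everywhere
\[
|D\psi|\le L\,,\qquad|(D\psi)^{-1}|\le\frac L\delta\,,\qquad
\frac{\delta^m}L\le\det D\psi\le L\,,
\]
and $\det D\psi\le L\delta^m$ almost everywhere on $K'$.
\end{lemma}
\begin{proof}
We work with the closed cubes of the grid $h\Z^n$.

(a) Call a cube occupied if it meets $K'$. In each row parallel to $e_1$, take
every maximal run of consecutive occupied cubes together with the unoccupied cube
that follows it. This gives finitely many boxes $R\subset K$ which have disjoint
interiors and cover $K'$. We set $\psi=\id$ outside these boxes.

Fix one box $R$, and translate so that the centre of its unoccupied cube is the
origin. Let $\mu(x)=\inf\{s>0:x\in sR\}$. Since
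$B_{h/2}\subset R\subset B_{10}$, we have $|\nabla\mu|\le2/h$ and
$|x|\le10\mu(x)$. With $\mu_0=h/20$ it follows that $\mu>\mu_0$ on $K'\cap R$.
Let $\zeta$ be affine on $[0,\mu_0]$ and on $[\mu_0,1]$, with $\zeta(0)=0$,
$\zeta(\mu_0)=1-\delta/2$ and $\zeta(1)=1$. Then
\[
\psi(x)=\frac{\zeta(\mu(x))}{\mu(x)}\,x
\]
is a bilipschitz map of $R$ onto itself which fixes $\partial R$ pointwise.
Since $x\cdot\nabla\mu=\mu$, the matrix $\Pi=x\otimes\nabla\mu/\mu$ is a
projection of rank one, and $|\Pi|\le20/h$. We compute
\begin{gather*}
D\psi=\frac\zeta\mu(\Id-\Pi)+\zeta'\,\Pi\,,\qquad
(D\psi)^{-1}=\frac\mu\zeta(\Id-\Pi)+\frac1{\zeta'}\,\Pi\,,\\
\det D\psi=\Big(\frac\zeta\mu\Big)^{n-1}\zeta'\,.
\end{gather*}
Here $1\le\zeta/\mu\le1/\mu_0$. Further, $1\le\zeta'\le1/\mu_0$ for $\mu<\mu_0$,
and $\delta/2\le\zeta'\le\delta$ for $\mu>\mu_0$. The estimates follow.

(b) Let $Z\subset K$ be the union of the squares which meet the closed
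$h$-neighbourhood of $K'$. Let $Y$ be the closure of the unbounded component of
$\R^2\setminus Z$, and put $V=\R^2\setminus Y$. The set $Y$ is a union of
squares, and $\dist(K',Y)\ge h$. Since $\R^2\setminus K$ is connected, it is
contained in $Y$, so $V\subset K$. Since $Y\cup\{\infty\}$ is connected, every
component of $V$ is simply connected.

Let $D$ be a component of $V$ which meets $K'$. It contains at most $Ch^{-2}$
squares. Any two points of $K'\cap D$ can be joined by a polygonal path through
the centres of successive squares of $D$ with a common side. This path has
length at most $C/h$ and stays at distance at least $h/4$ from $\partial D$. The
density of the hyperbolic metric of $D$ is at most $2/\dist(\cdot,\partial D)$.
Hence $K'\cap D$ has hyperbolic diameter at most $Ch^{-2}$. If $g:B_1\to D$ is a
Riemann map with $g(0)\in K'$, we obtain
\[
g^{-1}(K'\cap D)\subset\overline{B_s}\,,\qquad1-s=\exp(-Ch^{-2})\,.
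\]
Put $s'=(1+s)/2$. Let $\chi$ be the radial homeomorphism of $B_1$ with
$\chi(z)=\delta z$ for $|z|\le s$, $\chi(z)=z$ for $|z|\ge s'$, and affine profile
in between. The singular values of $D\chi$ lie in $[\delta,2/(1-s)]$, and both
equal $\delta$ on $B_s$. By Koebe's distortion theorem,
$|g'(z)/g'(z')|\le C(1-s)^{-4}$ for $z,z'\in B_{s'}$. We set
$\psi=g\circ\chi\circ g^{-1}$ on each such component $D$, and $\psi=\id$
elsewhere. The chain rule gives the estimates.
\end{proof}

\subsection{Filling a hole}

\begin{lemma}[Extension]\label{lemfill}
Assume (\ref{eqtheta}) and, if $n\ge3$, (\ref{eqrate}). Let
$A=B_6\setminus\overline{B_1}$. For every $M>0$ there is $C_M>0$ with the
following property. If $u\in W^{1,p}(A;\R^n)$ satisfies
\[
|u-\id|\le\tfrac12\ \text{ on }A\,,\qquad\int_A\Phi(Du)\,dx\le M\,,
\]
then there is $v\in W^{1,p}(B_6;\R^n)$ with $v=u$ on $B_6\setminus B_5$,
$|v|\le7$, and $\int_{B_6}\Phi(Dv)\,dx\le C_M$.
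\end{lemma}
\begin{proof}
\emph{Step 1: Exponents.} Let $q$ and $a$ be as in (\ref{eqsub}). If $n=2<p$, set
$m=2$ and $\gamma=1$. In all other cases set $m=1$ and choose $\gamma$ with
\[
1-\frac1p<\gamma<\frac{1+q}{nq}\,.
\]
This is possible because $1/q>n-1-n/p$. For $n\ge3$ this inequality is
(\ref{eqrate}), and for $n=p=2$ it is trivial. In all cases $n\gamma\ge m$, and
\begin{equation}\label{eqsigma}
\sigma=\min\{m,\ m+p(\gamma-1),\ m-q(n\gamma-m),\ m+a(n\gamma-m)\}>0\,.
\end{equation}

\emph{Step 2: Nested sets.} For $k\ge1$ put $r_k=3+1/k$ and
\[
K_k=\overline{B_2}\cup\{x\in A:|u(x)|\le r_k\}\,,\qquad
S_k=K_k\setminus K_{k+1}\,.
\]
The sets $K_k$ are compact and decreasing, and
$\overline{B_{5/2}}\subset K_k\subset\overline{B_{9/2}}$. Their complements are
connected. Indeed, a bounded component of $\R^n\setminus K_k$ would be compactly
contained in $A$, with $|u|>r_k$ inside and $|u|\le r_k$ on the boundary,
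contrary to (\ref{eqmax}).

Suppose that $x\in K_{k+1}$, $y\notin K_k$ and $|x-y|\le1/4$. Then
$B(x,1)\Subset A$ and $|u(x)-u(y)|\ge1/(k(k+1))$. By (\ref{eqmodulus}), and by
Morrey's inequality if $p>n$, we obtain
$\dist(K_{k+1},\R^n\setminus K_k)\ge3\sqrt n\,h_k$ for some $h_k\in(0,1)$ with
\[
\log\frac1{h_k}\le C_Mk^{2n}\,,\qquad\text{and}\qquad
\frac1{h_k}\le C_Mk^{2p/(p-n)}\ \text{ if }p>n\,.
\]
Thus Lemma~\ref{lemcompress} applies to $K_{k+1}\subset K_k$ with our value of
$m$. Its constant $L_k\ge1$ obeys $\log L_k\le C_Mk^b$, where $b=2n$ if $m=1$ and
$b=4p/(p-2)$ if $m=2$.

\emph{Step 3: Compression in the domain.} Let $\kappa\in(0,1)$, to be fixed
below, and set
\[
t_k=(1+\kappa)^k-1\,,\qquad\delta_k=e^{t_{k-1}-t_k}\,.
\]
Then $t_0=0$ and $\kappa\le t_k-t_{k-1}\le\kappa(t_k+1)$. For quantities
depending on $k$ we write $X\lesssim Y$ if
\[
X\le\exp(C_1k^{b+1}+C_0\kappa t_k)\,Y\,.
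\]
Here $C_0$ depends only on $n,p,q,a,\gamma$, while $C_1$ may also depend on
$\theta$, $M$ and $\kappa$. Both constants may change from one occurrence to the
next. In particular $L_1\cdots L_k\lesssim1$ and $e^{-t_{k-1}}\lesssim e^{-t_k}$.

Let $\psi_k$ be the map from Lemma~\ref{lemcompress} for $K_{k+1}\subset K_k$ and
$\delta=\delta_k$. Put $\iota_k=\psi_1\circ\dots\circ\psi_k$ and
$J_k=\det D\iota_k$. Each $\psi_j$ maps $K_j$ onto itself. So for $x\in K_k$ and
$j<k$, the point $\psi_{j+1}\circ\dots\circ\psi_k(x)$ lies in $K_{j+1}$, where
$\det D\psi_j\le L_j\delta_j^m$. The chain rule gives, almost everywhere on $K_k$,
\begin{equation}\label{eqiota}
|D\iota_k|\lesssim1\,,\qquad|(D\iota_k)^{-1}|\lesssim e^{t_k}\,,\qquad
e^{-mt_k}\lesssim J_k\lesssim e^{-mt_k}\,.
\end{equation}
The compact sets $N_k=\iota_k(K_k)$ satisfy $N_1=K_1$ and
$N_{k+1}=\iota_k(K_{k+1})\subset N_k$. Hence
$N_k\setminus N_{k+1}=\iota_k(S_k)$ and $|N_k|\lesssim e^{-mt_k}$.

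\emph{Step 4: Collapse in the target.} Let $\rho(r)=0$ for $r\le3$ and
$\rho(r)=r$ for $r\ge4$. Let $\rho(r_k)=4e^{-\gamma t_{k-1}}$, with $\rho$ affine
on each interval $[r_{k+1},r_k]$. Define $P(y)=\rho(|y|)y/|y|$. For
$r_{k+1}<r=|y|<r_k$ the singular values of $DP(y)$ are $\rho(r)/r$ and
\[
\rho'(r)=4k(k+1)e^{-\gamma t_{k-1}}(1-\delta_k^\gamma)\,.
\]
As $\delta_k\le e^{-\kappa}$, they lie between $c_\kappa e^{-\gamma t_k}$ and
$8k^2e^{-\gamma t_{k-1}}$. So $P$ is Lipschitz, and almost everywhere on $S_k$
the function $J_P=\det DP(u)$ and the matrix $DP(u)$ obey
\begin{equation}\label{eqP}
|DP(u)|\lesssim e^{-\gamma t_k}\,,\qquad
e^{-n\gamma t_k}\lesssim J_P\lesssim e^{-n\gamma t_k}\,.
\end{equation}

\emph{Step 5: Energy.} With $N=\bigcap_kN_k$ we define
\[
v=\begin{cases}
u&\text{on }B_6\setminus K_1\,,\\
P\circ u\circ\iota_k^{-1}&\text{on }\iota_k(S_k),\ k\ge1\,,\\
0&\text{on }N\,.
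\end{cases}
\]
Clearly $|v|\le7$. On $B_6\setminus K_1$ we have $P\circ u=u$, and for $j<k$ we
have $\iota_k=\iota_j$ outside $K_{j+1}$. Therefore
$v=P\circ u\circ\iota_k^{-1}$ on the whole open set $B_6\setminus N_{k+1}$, and
$v\in W^{1,p}_{\rm loc}(B_6\setminus N)$. A change of variables, (\ref{eqtheta})
and (\ref{eqsub}) give
\begin{align*}
\int_{\iota_k(S_k)}\Phi(Dv)\,dx
&=\int_{S_k}\Phi\big(DP(u)\,Du\,(D\iota_k)^{-1}\big)J_k\,dx\\
&\le C\int_{S_k}\omega_k\,\Phi(Du)\,dx\,,
\end{align*}
where
\[
\omega_k=J_k\Big(1+|DP(u)|^p|(D\iota_k)^{-1}|^p
+\Big(\frac{J_P}{J_k}\Big)^{-q}+\Big(\frac{J_P}{J_k}\Big)^{a}\Big).
\]
By (\ref{eqiota}) and (\ref{eqP}), the four terms of $\omega_k$ decay with the
four exponents in (\ref{eqsigma}). Thus $\omega_k\lesssim e^{-\sigma t_k}$. We now
fix $\kappa$ so small that $C_0\kappa\le\sigma/2$ in this estimate and in the one
for $|N_k|$. Since $t_k$ grows exponentially in $k$, we conclude that $|N|=0$ and
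$\sup_k\|\omega_k\|_{L^\infty(S_k)}\le C_M$. Summing over $k$ yields
$\int_{B_6\setminus N}\Phi(Dv)\,dx\le C_M$.

It remains to see that $v\in W^{1,p}(B_6)$. Let $P_k$ be the radial map with
profile $(\rho-\rho(r_{k+1}))_+$. The function $P_k\circ u$ vanishes on
$A\cap K_{k+1}$, so its extension by zero belongs to $W^{1,p}(B_6)$. The same is
then true of $v_k=P_k\circ u\circ\iota_k^{-1}$. We have
$|v_k-v|\le\rho(r_{k+1})\to0$. Since $|DP_k|\le|DP|$, the bound on the weights
$\omega_j$ shows that $Dv_k$ is bounded in $L^p$. This completes the proof.
\end{proof}

\begin{remark}\label{remcof}
Let $n\ge3$, and add $|\cof F|^s$ with $s\ge1$ to $\Phi$. Both (\ref{eqsub}) and
(\ref{eqjensen}) persist. Since $|\cof(D\iota_k)^{-1}|=|D\iota_k|/J_k$, the weight
$\omega_k$ acquires the term
\[
J_k\big(|DP(u)|^{n-1}|D\iota_k|/J_k\big)^s
\lesssim\exp\big(-[1+s((n-1)\gamma-1)]\,t_k\big)\,.
\]
The bracket is positive because $(n-1)\gamma>(n-1)^2/n>1$. Nothing else in the
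paper changes.
\end{remark}

\section{Construction of maps with affine boundary values}

\subsection{An immersion of the perforated half-space}

Let $H=\{x_n>0\}$ and $\ell(x)=\min\{x_n,1\}$. The strip $\{0<x_n\le2\}$ is tiled
by the Whitney cubes
\[
T=2^{-k}\big((z,1)+[0,1]^n\big)\,,\qquad z\in\Z^{n-1},\ k\ge0\,.
\]
We write $x_T$ for the centre and $\ell_T$ for the side length of $T$, so that
$\ell_T\le\ell\le2\ell_T$ on $T$. Put
\[
G=H\setminus\bigcup_T\overline B(x_T,\ell_T/32)\,,\qquad
G'=H\setminus\bigcup_T\overline B(x_T,\ell_T/16)\,.
\]

We need the relative $h$-principle for immersions of open manifolds, which goes
back to Hirsch and Gromov, see \cite[Section~7.2]{EM}. Let $V$ and $Y$ be
parallelized $n$-manifolds. A formal immersion is a continuous pair $g:V\to Y$,
$A:V\to\Rp$. Let $B\subset V$ be closed, and assume that every point of
$V\setminus B$ is the origin of a proper ray in $V$ which avoids $B$. Assume also
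that $g$ is smooth with $A=Dg$ near $B$. The theorem states that $(g,A)$ is
homotopic through formal immersions, relative to a neighbourhood of $B$, to a
pair $(\tilde g,D\tilde g)$ with $\tilde g$ a smooth immersion.

\begin{lemma}\label{lemimm}
There are $\alpha\in C^\infty(G;\R^n)$ and $C_\alpha>0$ such that $\alpha=\id$ on
$\{x_n>2-1/C_\alpha\}$ and, on $G$,
\begin{equation}\label{eqalpha}
|\alpha-\id|+\ell\,|D\alpha|+\ell^2|D^2\alpha|\le C_\alpha\,,\qquad
\ell^n\det D\alpha\ge1/C_\alpha\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $\calC=(\R^{n-1}/\Z^{n-1})\times\R$ and
$x_*=(\frac12,\dots,\frac12,\frac32)\in\calC$. We apply the $h$-principle three
times. First take $V=\calC$, $B=\emptyset$ and $A=\Id$. This gives an immersion
$\beta_*:\calC\to\R^n$ such that $D\beta_*:\calC\to\Rp$ is null-homotopic.

Next take $V=\calC\setminus\{x_*\}$ and $B=\{x_n\le1\}\cup\{x_n\ge2\}$. The
required rays are those which run into the puncture $x_*$. Prescribe
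$\beta_*(2x)$ near $\{x_n\le1\}$ and $\beta_*(x)$ near $\{x_n\ge2\}$. Both
derivatives are null-homotopic and $\Rp$ is connected, so these data extend to a
formal immersion. We obtain an immersion $\beta_0:V\to\R^n$ with the prescribed
values. Define
\[
\beta(x)=\beta_0(2^kx)\qquad\text{for }x\in G,\ 2^{-k}\le x_n\le2^{1-k},\ k\ge1\,.
\]
On both sides of $\{x_n=2^{-k}\}$ this equals $\beta_*(2^{k+1}x)$, so $\beta$ is
smooth. By scaling and periodicity, $|\beta|+\ell|D\beta|+\ell^2|D^2\beta|$ is
bounded on $G\cap\{x_n\le1\}$, and $\ell D\beta$ stays in a compact subset of
$\Rp$. For a large fixed $\lambda$, the matrices $\ell(s\Id+\lambda D\beta)$ with
$s\in[0,1]$ also stay in a compact subset of $\Rp$. Hence
$\alpha=\id+\lambda\beta$ satisfies (\ref{eqalpha}) on $G\cap\{x_n\le1\}$.
Moreover, for some $\tau>0$ the map $x+\lambda\beta_*(2x)$ is an immersion of
$\{|x_n-1|<\tau\}$ into $\calC$ with null-homotopic derivative.

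Finally take $V=\{x\in\calC:x_n>1-\tau\}\setminus\{x_*\}$, with $B$ as before and
target $Y=\calC$. Let $g(x)=x+\zeta(x_n)\lambda\beta_*(2x)$, where $\zeta=1$ near
$(-\infty,1]$ and $\zeta=0$ near $[2,\infty)$. Again $Dg$ extends from a
neighbourhood of $B$ to a map $A:V\to\Rp$. We obtain an immersion which is
homotopic to $g$ relative to a neighbourhood of $B$. Lifting the homotopy to
$\R^n$ gives an immersion $\alpha$ on $G\cap\{x_n\ge1\}$ which equals
$x+\lambda\beta_*(2x)$ near $\{x_n=1\}$ and $x$ near $\{x_n\ge2\}$, and for which
$\alpha-\id$ is periodic in $x_1,\dots,x_{n-1}$. On this part of $G$ the bounds
(\ref{eqalpha}) follow by compactness.
\end{proof}

\subsection{Cut-off}

We call a sequence $u_j\in W^{1,p}_{\rm loc}(U;\R^n)$ \emph{admissible on $U$} if
$u_j\to\id$ locally uniformly and there is $M$ such that
\begin{equation}\label{eqadm}
\limsup_{j\to\infty}\int_K\Phi(Du_j)\,dx\le M|K|\qquad
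\text{for every compact }K\subset U\,.
\end{equation}
From now on the assumptions of Theorem~\ref{theobounds} are in force.

\begin{lemma}\label{lemhalf}
Let $U'\Subset U$ be open sets, let $\Pi$ be an open half-space, and let $u_j$ be
admissible on $U$. Along a subsequence there are $\eps_j\to0$ and a sequence
$v_j$, admissible on $U'$, such that for $x\in U'$
\begin{enumerate}
\item $v_j(x)=u_j(x)$ if $B(x,\eps_j)\subset\Pi$;
\item $v_j(x)=x$ if $x\notin\Pi$;
\item $v_j(x)=x$ if $u_j=\id$ on $B(x,\eps_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
After conjugation with a rigid motion we may assume that $\Pi=H$. Let
$R=C_\alpha+n+2$, and let $\eps>0$ be small in terms of $\alpha$. For $\eta>0$ put
$U_\eta=U'/\eta$ and $w(x)=u_j(\eta x)/\eta$. We first take $\eta$ small and then
$j\ge j(\eta)$ large. Then $w$ is defined on the $3R$-neighbourhood of $U_\eta$,
it satisfies $|w-\id|\le\eps$ there, and
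\begin{equation}\label{eqM1}
\int_{B(y,R)}\Phi(Dw)\,dx\le M_1\qquad\text{whenever }\dist(y,U_\eta)\le R\,.
\end{equation}
Here $M_1$ depends only on $M$, $n$ and $R$. Indeed, for fixed $\eta$ only
finitely many unit cubes of the integer grid are involved, and by (\ref{eqadm})
the integral over each of them is eventually at most $M+1$. Below we consider
only points at distance less than $R$ from $U_\eta$, and only Whitney cubes which
meet $U_\eta$.

\emph{Step 1: Lifting.} By (\ref{eqalpha}) and the inverse function theorem there
are $c_1,c_2\in(0,1)$ with the following properties. For every $x\in G'$ the ball
$B^x=B(x,c_1\ell(x))$ lies in $G$, its image under $\alpha$ contains
$B(\alpha(x),c_2)$, and
\[
|y-y'|\le C\ell(x)\,|\alpha(y)-\alpha(y')|\qquad\text{for }y,y'\in B^x\,.
\]
For $\eps<c_2$ let $\hat w(x)$ be the unique point of $B^x$ with
$\alpha(\hat w(x))=w(\alpha(x))$. Then
\begin{equation}\label{eqdispl}
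|\hat w(x)-x|\le C\eps\,\ell(x)\,.
\end{equation}
If $\eps$ is small, it follows that $\hat w=(\alpha|_{B^x})^{-1}\circ w\circ\alpha$
in a neighbourhood of $x$, and that $\hat w=w$ on $\{x_n\ge2\}$. In particular
$\hat w\in W^{1,p}_{\rm loc}$ and
\[
D\hat w=\big(\ell D\alpha(\hat w)\big)^{-1}\,Dw(\alpha)\,\big(\ell D\alpha\big)\,,
\]
where $\ell=\ell(x)$ in both factors. The two outer factors range over a fixed
compact subset of $\Rp$. By (\ref{eqsub}),
$\Phi(D\hat w)\le C\,\Phi(Dw)\circ\alpha$. We cover $T\cap G'$ by a bounded number
of balls $B^x$ and change variables in each of them. Using (\ref{eqalpha}) and
(\ref{eqM1}) we find
\begin{equation}\label{eqlift}
\int_{T\cap G'}\Phi(D\hat w)\,dx
\le C\ell_T^n\int_{B(x_T,R)}\Phi(Dw)\,dx\le CM_1|T|\,.
\end{equation}

\emph{Step 2: Filling.} By (\ref{eqdispl}) and (\ref{eqlift}), for small $\eps$
the map
\[
y\mapsto\frac{16}{\ell_T}\Big(\hat w\Big(x_T+\frac{\ell_T}{16}y\Big)-x_T\Big)\,,
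\qquad y\in B_6\setminus\overline{B_1}\,,
\]
satisfies the hypotheses of Lemma~\ref{lemfill}, with an energy bound independent
of $T$, $\eta$ and $j$. In the ball $B(x_T,6\ell_T/16)\subset T$ we replace
$\hat w$ by the rescaled extension. If $\hat w=\id$ on $T\cap G'$, we use the
identity as the extension. The resulting map $z$ has no holes, is locally in
$W^{1,p}$ on $U_\eta\cap H$, and satisfies
\[
\int_T\Phi(Dz)\,dx\le C_M|T|\,,\qquad|z-\id|\le C\ell_T\ \text{ on }T\,.
\]
Hence $Dz$ is $p$-integrable up to $\{x_n=0\}$, and $|z(x)-x|\le Cx_n$ in the
strip. The extension of $z$ by the identity to $\{x_n\le0\}$ therefore belongs to
$W^{1,p}(U_\eta)$.

\emph{Step 3: Conclusion.} The map $v(x)=\eta z(x/\eta)$ equals $u_j$ for
$x_n\ge2\eta$ and the identity for $x_n\le0$. On
$\Sigma_\eta=U'\cap\{0<x_n<2\eta\}$ we have
\[
|v-\id|\le C\eta\,,\qquad\int_{\Sigma_\eta}\Phi(Dv)\,dx\le C(M,U')\,\eta\,.
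\]
If $x\in T$ and $w=\id$ on $B(x,2R)$, then $\hat w=\id$ on $T\cap G'$, and so
$z(x)=x$. We choose $\eta_i\to0$ and increasing indices $j_i\ge j(\eta_i)$. The
corresponding maps $v$ are admissible on $U'$ with constant $M+\Phi(\Id)$, and
they have the three stated properties with $\eps_{j_i}=2R\eta_i$.
\end{proof}

\begin{lemma}[Cut-off]\label{lemcut}
Let $u_j$ be admissible on $Q_2$. Along a subsequence there is a sequence $v_j$,
admissible on $Q_{3/2}$, such that for every $\eps\in(0,1/2)$ and all
sufficiently large $j$
\[
v_j=u_j\ \text{ on }Q_{1-\eps}\,,\qquad
v_j=\id\ \text{ on }Q_{3/2}\setminus Q_{1+\eps}\,.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemhalf} successively to the $2n$ half-spaces
$\{\pm x_i<1\}$, on a decreasing chain of cubes from $Q_2$ to $Q_{3/2}$. The first
property in that lemma gives the first identity. A point outside $Q_{1+\eps}$ has
distance at least $\eps$ from one of the half-spaces. After the corresponding
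step the map is the identity on a ball of fixed radius around this point. By the
third property, each later step reduces that radius only by $o(1)$.
\end{proof}

\subsection{Lower bound}

We now use the blow-up method of Fonseca and M\"uller \cite{FM}.

\begin{lemma}\label{lemlower}
If $u_j\weakto u$ in $W^{1,p}(\Omega;\R^n)$, then
\[
\int_\Omega\Wp(Du)\,dx\le\liminf_{j\to\infty}\int_\Omega W(Du_j)\,dx\,.
\]
\end{lemma}
\begin{proof}
We may assume that the right-hand side is a finite limit. By (\ref{eqgrowth}),
after passing to a subsequence, $W(Du_j)\calL^n$ and $\Phi(Du_j)\calL^n$ converge
weakly$^*$ to finite measures $\mu$ and $\nu$ on $\Omega$. Let $\mu_a$ and $\nu_a$
be the densities of their absolutely continuous parts. It suffices to prove that
$\Wp(Du)\le\mu_a$ almost everywhere.

For almost every $x_0$ the following holds as $r\to0$, with $F=Du(x_0)$. The
measures $r^{-n}\mu(x_0+r\,\cdot)$ and $r^{-n}\nu(x_0+r\,\cdot)$ converge
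weakly$^*$ to $\mu_a(x_0)\calL^n$ and $\nu_a(x_0)\calL^n$, and
$(u(x_0+rx)-u(x_0))/r\to Fx$ in $L^p(Q_2)$. Fix such a point. A diagonal argument
gives $r_i\to0$ and $j_i\to\infty$ such that the maps
\[
w_i(x)=\frac{u_{j_i}(x_0+r_ix)-u(x_0)}{r_i}
\]
converge to $Fx$ in $L^p(Q_2)$, and such that, weakly$^*$ in $Q_2$,
\[
W(Dw_i)\calL^n\weakto\mu_a(x_0)\calL^n\,,\qquad
\Phi(Dw_i)\calL^n\weakto\nu_a(x_0)\calL^n\,.
\]
In particular $w_i$ is bounded in $W^{1,p}_{\rm loc}(Q_2)$. By (\ref{eqmodulus})
it converges locally uniformly.

Since $p\ge n$, we have $\det Dw_i\to\det F$ in distributions \cite{Ball77}. Let
$\phi\in C_c^\infty(Q_2)$ be nonnegative with integral one. By Jensen's
inequality, $\theta(\int\phi\det Dw_i\,dx)$ is bounded. As $\theta$ diverges at
zero, $\det F>0$.

By (\ref{eqsub}) the sequence $F^{-1}w_i$ is admissible on $Q_2$. Let $v_i$ be the
sequence from Lemma~\ref{lemcut}, and fix $\eps\in(0,1/4)$. For large $i$ the map
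$Fv_i$ on $Q_{1+\eps}$ is, after scaling, a test function in (\ref{eqdefWp}).
Therefore
\[
|Q_{1+\eps}|\,\Wp(F)\le\int_QW(Dw_i)\,dx
+C\,\Phi(F)\int_{Q_{1+\eps}\setminus Q_{1-\eps}}\Phi(Dv_i)\,dx\,.
\]
Since $v_i$ is admissible, the upper limit of the right-hand side is at most
$|Q|\,\mu_a(x_0)+C'\eps$, with $C'$ independent of $\eps$. Letting $\eps\to0$
gives $\Wp(F)\le\mu_a(x_0)$.
\end{proof}

\section{Construction of recovery sequences}

This section follows the method of \cite{CD} and does not use (\ref{eqrate}).

\subsection{Local construction}

\begin{lemma}\label{lemlocal}
Let $u\in W^{1,p}(\Omega;\R^n)$ with $\Phi(Du)\in L^1$, and let $\eta>0$. Almost
every $x_0\in\Omega$ lies in arbitrarily small cubes $Q'\Subset\Omega$ for which
there is $z\in u+W^{1,p}_0(Q';\R^n)$ with
\[
\int_{Q'}W(Dz)\,dx\le\int_{Q'}(\Wp(Du)+\eta)\,dx\,.
\]
\end{lemma}
\begin{proof}
Let $x_0$ be a Lebesgue point of $Du$, $\Phi(Du)$ and $\Wp(Du)$ with
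$F=Du(x_0)\in\Rp$. Choose $\varphi\in\id+W^{1,p}_0(Q;\R^n)$ with
\[
\fint_QW(FD\varphi)\,dx\le\Wp(F)+\frac\eta2\,.
\]
By (\ref{eqgrowth}) and (\ref{eqsub}), $\Phi(D\varphi)\in L^1$. Extending
$\varphi$ by the identity and using (\ref{eqmax}), we see that $\varphi$ is
continuous and that $\varphi(Q)\subset\overline Q$.

For small $r$ put $u_r(y)=u(x_0+ry)/r$ on $Q_2$. For $\xi\in Q$ put
$z_\xi(x)=u_r(\xi+\varphi(x))$ on $Q$. By Lemma~\ref{lemchain}, for almost every
$\xi$ this map lies in $u_r(\xi+\cdot)+W^{1,p}_0(Q;\R^n)$ and obeys the chain
rule. Therefore
\[
\int_Q\int_QW(Dz_\xi)\,dx\,d\xi
=\int_Q\int_{\varphi(x)+Q}W\big(Du_r(y)D\varphi(x)\big)\,dy\,dx\,.
\]
As $r\to0$, the integrand on the right converges in measure on $Q\times Q_2$ to
$W(FD\varphi(x))$. It is bounded by $C\,\Phi(Du_r(y))\Phi(D\varphi(x))$, which
converges in $L^1(Q\times Q_2)$. So the right-hand side tends to
$|Q|\int_QW(FD\varphi)\,dx$. For every small $r$ we thus find a set of $\xi$ of
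positive measure on which
\[
\fint_QW(Dz_\xi)\,dx\le\Wp(F)+\frac{3\eta}4\le\fint_{\xi+Q}\Wp(Du_r)\,dy+\eta\,.
\]
The last inequality holds because $x_0$ is a Lebesgue point of $\Wp(Du)$. Scaling
back proves the assertion for the cube $Q'=x_0+r(\xi+Q)$, which contains $x_0$.
\end{proof}

\subsection{Upper bound}

\begin{lemma}[Recovery sequence]\label{lemrecovery}
For every $u\in W^{1,p}(\Omega;\R^n)$ there is a sequence $u_j\weakto u$ in
$W^{1,p}$ with $u_j-u\in W^{1,p}_0$ and
\[
\limsup_{j\to\infty}\int_\Omega W(Du_j)\,dx\le\int_\Omega\Wp(Du)\,dx\,.
\]
\end{lemma}
\begin{proof}
If the right-hand side is infinite, take $u_j=u$. Otherwise $\Phi(Du)$ and
$W(Du)$ are integrable by (\ref{eqjensen}) and (\ref{eqgrowth}). Apply
Lemma~\ref{lemlocal} with $\eta=1/j$. By Vitali's covering theorem we can select
finitely many disjoint cubes $Q'$ of diameter less than $1/j$ such that the
integral of $W(Du)$ over the rest of $\Omega$ is less than $1/j$. Let $u_j$ be the
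map $z$ in each of these cubes, and $u_j=u$ elsewhere. Then
\[
\int_\Omega W(Du_j)\,dx\le\int_\Omega\Wp(Du)\,dx+\frac{1+|\Omega|}j\,.
\]
In particular $Du_j$ is bounded in $L^p$. Poincar\'e's inequality in each cube
gives $\|u_j-u\|_p\le C/j$, so $u_j\weakto u$.
\end{proof}

\appendix
\section{Composition of two Sobolev functions}

For Lipschitz $\varphi$ the following chain rule is proved in
\cite[Appendix~A]{CD}, by the same averaging argument. We use Borel
representatives of $u$ and $Du$.

\begin{lemma}\label{lemchain}
Let $\varphi\in\id+W^{1,p}_0(Q;\R^n)$ be continuous with
$\varphi(Q)\subset\overline Q$, and let $u\in W^{1,p}(Q_2;\R^n)$. For almost every
$\xi\in Q$ the map $z=u(\xi+\varphi)$ belongs to
$u(\xi+\cdot)+W^{1,p}_0(Q;\R^n)$, and $Dz=Du(\xi+\varphi)D\varphi$.
\end{lemma}
\begin{proof}
Choose $u^k\in C^\infty(\overline{Q_2};\R^n)$ such that
\[
g=\sum_k\big(|u^k-u|^p+|Du^k-Du|^p\big)\in L^1(Q_2)\,.
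\]
By Fubini's theorem,
\[
\int_Q\int_Qg(\xi+\varphi(x))\,(1+|D\varphi(x)|^p)\,dx\,d\xi
\le\|g\|_{L^1(Q_2)}\int_Q(1+|D\varphi|^p)\,dx<\infty\,.
\]
So the inner integral is finite for almost every $\xi$. For such $\xi$ we have
$u^k(\xi+\varphi)\to z$ and
$Du^k(\xi+\varphi)D\varphi\to Du(\xi+\varphi)D\varphi$ in $L^p(Q)$. The assertions
hold for each $u^k$, and they pass to the limit.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AF} E. Acerbi, N. Fusco, Semicontinuity problems in the calculus of
variations, \emph{Arch. Rational Mech. Anal.} 86 (1984), 125--145.

\bibitem{AFGKK1} K. Astala, D. Faraco, A. Guerra, A. Koski, J. Kristensen, The
local Burkholder functional, quasiconvexity and Geometric Function Theory,
arXiv:2309.03495.

\bibitem{AFGKK2} K. Astala, D. Faraco, A. Guerra, A. Koski, J. Kristensen, Lower
semicontinuity, Stoilow factorization and principal maps, arXiv:2401.16138.

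\bibitem{Ball77} J. M. Ball, Convexity conditions and existence theorems in
nonlinear elasticity, \emph{Arch. Rational Mech. Anal.} 63 (1977), 337--403.

\bibitem{Ball02} J. M. Ball, Some open problems in elasticity, in \emph{Geometry,
Mechanics, and Dynamics}, Springer, 2002, 3--59.

\bibitem{BM} J. M. Ball, F. Murat, $W^{1,p}$-quasiconvexity and variational
problems for multiple integrals, \emph{J. Funct. Anal.} 58 (1984), 225--253.

\bibitem{BKa} B. Bene\v sov\'a, M. Kampschulte, Gradient Young measures generated
by quasiconformal maps in the plane, arXiv:1409.1552.

\bibitem{BKr} B. Bene\v sov\'a, M. Kru\v z\'\i k, Characterization of gradient
Young measures generated by homeomorphisms in the plane, arXiv:1308.3377.

\bibitem{BKsurvey} B. Bene\v sov\'a, M. Kru\v z\'\i k, Weak lower semicontinuity
of integral functionals and applications, \emph{SIAM Rev.} 59 (2017), 703--766.

\bibitem{Brown} M. Brown, A proof of the generalized Schoenflies theorem,
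\emph{Bull. Amer. Math. Soc.} 66 (1960), 74--76.

\bibitem{CF} M. Cicalese, N. Fusco, A note on relaxation with constraints on the
determinant, \emph{ESAIM Control Optim. Calc. Var.} 25 (2019).

\bibitem{CD} S. Conti, G. Dolzmann, On the theory of relaxation in nonlinear
elasticity with constraints on the determinant, \emph{Arch. Rational Mech. Anal.}
217 (2015), 413--437. Numbering as in arXiv:1403.5779.

\bibitem{Dac} B. Dacorogna, \emph{Direct Methods in the Calculus of Variations},
Springer, 1989.

\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the
$h$-Principle}, Graduate Studies in Mathematics 48, AMS, 2002.

\bibitem{FG} I. Fonseca, W. Gangbo, \emph{Degree Theory in Analysis and
Applications}, Oxford University Press, 1995.

\bibitem{FM} I. Fonseca, S. M\"uller, Quasi-convex integrands and lower
semicontinuity in $L^1$, \emph{SIAM J. Math. Anal.} 23 (1992), 1081--1098.

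\bibitem{IKO} T. Iwaniec, L. V. Kovalev, J. Onninen, Diffeomorphic approximation
of Sobolev homeomorphisms, \emph{Arch. Rational Mech. Anal.} 201 (2011),
1047--1067.

\bibitem{Kirby} R. C. Kirby, Stable homeomorphisms and the annulus conjecture,
\emph{Ann. of Math.} 89 (1969), 575--582.

\bibitem{KRW} K. Koumatos, F. Rindler, E. Wiedemann, Orientation-preserving Young
measures, \emph{Q. J. Math.} 67 (2016), 439--466.

\bibitem{MO} C. Mora-Corral, M. Oliva, Relaxation of nonlinear elastic energies
involving deformed configuration and applications to nematic elastomers,
arXiv:1706.09653.

\bibitem{Morrey} C. B. Morrey, Quasi-convexity and the lower semicontinuity of
multiple integrals, \emph{Pacific J. Math.} 2 (1952), 25--53.

\bibitem{OpenAI} OpenAI, Strong diffeomorphic approximation in three dimensions
for $1\le p\le2$, and Strong diffeomorphic approximation in three dimensions for
$p>2$, preprints, September 2026, github.com/openai/math.

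\bibitem{Sullivan} D. Sullivan, Hyperbolic geometry and homeomorphisms, in
\emph{Geometric Topology}, Academic Press, 1979, 543--555.

\bibitem{Sverak} V. \v Sver\'ak, Regularity properties of deformations with
finite energy, \emph{Arch. Rational Mech. Anal.} 100 (1988), 105--127.

\bibitem{VG} S. K. Vodop'yanov, V. M. Gol'dshtein, Quasiconformal mappings and
spaces of functions with generalized first derivatives, \emph{Siberian Math. J.}
17 (1976), 399--411.

\end{thebibliography}

\end{document}
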